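\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Ub}{\mathbb{U}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Gluing excursions into loops on the boundaries of\\ critical Brownian loop-soup clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
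\maketitle

\begin{abstract}
In a Brownian loop soup with the critical intensity $c=1$, the loops touching the outer boundary of an outermost cluster split into a Poisson point process of excursions. We show that, given these excursions, the conditional law of the loops is almost surely uniform on two configurations. This answers a question of Qian and Werner: the parity bit found by Lehmkuehler, Qian and Werner is all that the excursions forget. It follows that the critical loop soup is equivalent to a nested CLE$_4$ with a Poisson point process of excursions and one fair coin in each of its loops.

On the way, we prove that the gluing rule depends only on the endpoints of the excursions and commutes with every smooth orientation-preserving diffeomorphism of the circle. This symmetry yields a \emph{splitting lemma}, by which the gluings on different arcs are conditionally independent.
\end{abstract}

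\tableofcontents

\section{Introduction}

\subsection{Background and overview}

The Brownian loop soup of Lawler and Werner \cite{LW} is a conformally invariant Poisson point process of loops in a planar domain. At its critical intensity $c=1$, the outer boundaries of the outermost clusters form a CLE$_4$, by a theorem of Sheffield and Werner \cite{SW}. Qian and Werner \cite{QW19,QW18} described the soup inside such a boundary $\gamma$. The loops that avoid $\gamma$ form a new critical soup. The loops that touch $\gamma$, once cut at all their visits to $\gamma$, form an independent Poisson point process of Brownian excursions.

This description does not give the boundary-touching loops themselves. Each of them consists of infinitely many excursions, no two of which share an endpoint. Qian and Werner asked how much randomness is needed to glue the excursions back into loops \cite[Section 5.4]{QW19}.

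Critical loops can be rewired at their double points \cite{W16}, so double points on $\gamma$ would be one source of randomness. This was the motivation for Qian's generalized disconnection exponents $\xi_c$ \cite{Q21}. Gao, Li and Qian \cite{GLQ} proved up-to-constants estimates for the associated probabilities, and deduced that the double points on cluster boundaries have dimension $2-\xi_c(4)$. This number is positive for $c<1$ and zero for $c=1$. Gao, Li, Liu and Qian \cite{GLLQ} then showed that no such points exist when $c=1$.

Even so, the excursions do not determine the loops. Lehmkuehler, Qian and Werner \cite{LQW} found a parity, global along $\gamma$, which is a fair coin toss given the excursions. These works exclude one source of randomness and exhibit another, but they give no upper bound on the total amount. In this paper, we prove that the coin toss of \cite{LQW} is the only randomness.

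\subsection{Reconstruction of the loops from their excursions}

Let $\Gamma$ be a Brownian loop soup with intensity $c=1$ in the unit disk $\Ub$. Loops are unrooted, and loops and excursions are unoriented. Let $\gamma$ be the outer boundary of the outermost cluster surrounding $0$, let $O$ be its interior, and let $\psi:O\to\Ub$ be the conformal map with $\psi(0)=0$ and $\psi'(0)>0$. Let $\Lambda$ be the image under $\psi$ of the set of loops touching $\gamma$. Let $\Sigma$ be the set of all excursions of the loops of $\Lambda$ away from $\Tb:=\partial\Ub$.

\begin{theorem}\label{main-thm}
There exist measurable maps $\mathsf L_0,\mathsf L_1$ and a $\Lambda$-measurable random variable $\sigma$, uniform on $\{0,1\}$ and independent of $\Sigma$, such that
\[
\Lambda=\mathsf L_\sigma(\Sigma)\quad\text{almost surely.}
\]
The order in which $\mathsf L_0$ and $\mathsf L_1$ concatenate the excursions depends only on the collection of their pairs of endpoints.
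\end{theorem}

Iterating this result, one can go back from CLE$_4$ to the entire loop soup. Let $\nu_D$ denote the Brownian excursion measure in $D$, normalized as in Section~\ref{subsec:paths}.

\begin{corollary}\label{cor:soup}
Let $(\ell_j)$ be a nested CLE$_4$ in $\Ub$. Inside each $\ell_j$, sample independently a Poisson point process $\Sigma_j$ of excursions with intensity $\nu/4$ and a fair bit $\sigma_j$. There is a measurable function of $(\ell_j,\Sigma_j,\sigma_j)_j$ which is a critical Brownian loop soup in $\Ub$, and from which all these data can almost surely be recovered.
\end{corollary}

The maps $\mathsf L_0,\mathsf L_1$ come from a measurability argument, and we do not give an explicit algorithm for them. We also do not treat $c<1$. In that range the law of $\Sigma$ is unknown, although its intensity has recently been computed by Enguehard \cite{Eng}.

\subsection{Diffeomorphism invariance and splitting lemma}\label{subsec:intro-splitting}

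Theorem~\ref{main-thm} does not follow from the absence of double points, for two reasons. There could be other global variables besides the parity. Also, many microscopic choices could together affect the macroscopic loops even though no single one does, as in a majority vote.

We deal with the first issue by means of a symmetry. Let $\Xi$ be the set of \emph{chords}, namely the pairs of endpoints of the excursions in $\Sigma$. Let $\pi$ be the \emph{gluing}, which records how the chords follow one another along the loops. A \emph{re-pairing} of $\Xi$ is obtained by matching the endpoints of finitely many chords in a different way. Precise definitions are in Section~\ref{subsec:chords}.

\begin{theorem}\label{thm:diff}
The conditional law of $\pi$ given $\Sigma$ depends only on $\Xi$. Denoting it by $K(\Xi)$, we have the following.
\begin{enumerate}
\item[(i)] Almost surely, $K(\Xi')=K(\Xi)$ for every re-pairing $\Xi'$ of $\Xi$.
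\item[(ii)] For every smooth orientation-preserving diffeomorphism $g$ of $\Tb$, almost surely $K(g\Xi)=gK(\Xi)$.
\end{enumerate}
\end{theorem}

With diffeomorphisms, one can move the configuration in one arc while keeping the rest fixed. Together with a zero-one law, this gives the splitting lemma (Lemma~\ref{lem:splitting}): given $\Xi$ and the parity, the circle can be cut into arbitrarily short arcs which carry independent gluings.

We then deal with the second issue by an isoperimetric inequality of the type proved by Margulis and Talagrand \cite{Mar,Tal}. A piece of $\gamma$ of size $\eps$ can only influence the macroscopic gluing if it lies near an approximate double point. Let $M_\eps$ be the number of such locations. The estimate of \cite{GLQ}, with $\xi_1(4)=2$, shows that $\Eb(M_\eps)$ is bounded. By \cite{GLLQ}, we have $\Pb(M_\eps>0)\to0$. The inequality bounds the conditional variance of the gluing by
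\[
\Eb\big(\sqrt{M_\eps}\big)\le\sqrt{\Eb(M_\eps)\,\Pb(M_\eps>0)}\longrightarrow0 .
\]
The idea of proving measurability by controlling pivotal locations comes from the study of percolation as a noise; see \cite{BKS,SS}.

\subsection{Structure of the paper}

Section~\ref{sec:pre} states the earlier results that we use, and defines gluings and the parity. Theorem~\ref{thm:diff} is proved in Section~\ref{sec:diff}, and the splitting lemma in Section~\ref{sec:splitting}. Section~\ref{sec:pivotal} contains the bound on $M_\eps$ and the isoperimetric inequality. These ingredients are combined in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

For $a,b\in\Tb$, let $(a,b)$ be the counterclockwise open arc from $a$ to $b$. The sign $\equiv$ denotes congruence modulo $2$. The signs $\lesssim$ and $\asymp$ denote inequality and equality up to multiplicative constants. For a Jordan curve $\ell$, let $O_\ell$ be its interior. If $0\in O_\ell$, let $\psi_\ell:\ol{O_\ell}\to\ol\Ub$ be the uniformizing map, normalized like $\psi$. Curves are taken up to reparametrization. This loses no information, because a Brownian curve determines its time parametrization.

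We use the Mecke formula and three other standard facts on Poisson point processes. Adding finitely many independent points, with laws absolutely continuous with respect to the intensity, gives an absolutely continuous law. So does deleting all points in a set of finite intensity. Finally, if two Poisson processes have intensities with densities $f_1$ and $f_2$, then the total variation distance between their laws satisfies
\begin{equation}\label{eq:hellinger}
d_{\mathrm{TV}}\le\big\|\sqrt{f_1}-\sqrt{f_2}\big\|_{L^2}.
\end{equation}

\subsection{Brownian path measures}\label{subsec:paths}

We refer to \cite{LW} and \cite[Chapter 5]{Law} for the following facts. Let $D$ be a Jordan domain. Let $\mu^D_{x,y}$ be the measure on Brownian paths from $x$ to $y$ in $D$, whose mass is the Green's function $G_D(x,y)$. Let $\Pb^D_x$ be the law of a Brownian motion from $x$ stopped on $\partial D$.

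Rooting the Brownian loop measure $\mu^{\mathrm{loop}}_D$, or cutting $\mu^D_{x,y}$, at a time chosen according to Lebesgue measure gives respectively
\begin{equation}\label{eq:cut}
\int_D\mu^D_{z,z}\,dz\qquad\text{and}\qquad\int_D\mu^D_{x,z}\otimes\mu^D_{z,y}\,dz .
\end{equation}
Let $\nu_D$ be the conformally invariant measure on oriented Brownian excursions, normalized so that in the half-plane the endpoints have density $(x-y)^{-2}$. Cutting an excursion at two Lebesgue times and reversing the first piece gives a constant multiple of
\begin{equation}\label{eq:cut-exc}
\iint_{D^2}\Pb^D_x\otimes\mu^D_{x,y}\otimes\Pb^D_y\,dx\,dy .
\end{equation}

\subsection{Brownian loop soup}

The critical soup in $D$ is the Poisson point process with intensity $\frac12\mu_D^{\mathrm{loop}}$, with orientations forgotten. Two loops are in the same cluster if a finite chain of intersecting loops joins them. The outer boundaries of the closures of the outermost clusters are called \emph{CLE loops}.

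Assume that $0\in D$. We call a configuration \emph{regular} if the following hold.
\begin{itemize}
\item Its CLE loops are Jordan curves in $D$ with disjoint closed interiors, and one of them surrounds $0$.
\item Every loop lies in one of these closed interiors.
\item For each $\eps>0$, only finitely many loops and CLE loops have diameter above $\eps$.
\end{itemize}

\begin{proposition}[\cite{SW}; {\cite[Lemma 2.17]{GLQ}}]\label{prop:SW}
The critical soup in $D$ is a.s.\ regular. For every $\eps>0$, with positive probability all its clusters have diameter less than $\eps$.
\end{proposition}

\begin{theorem}[{\cite[Theorem 1]{QW19}}, \cite{QW18}; see also {\cite[Section 2]{LQW}}]\label{thm:QW}
Given the CLE loops, the configurations in their closed interiors are independent. After being mapped conformally to $\Ub$, each of them is the union of a copy of $\Lambda$ and an independent critical soup. The law of $\Lambda$ is M\"obius invariant and does not depend on $D$. The process $\Sigma$ is Poissonian with intensity $\nu_\Ub/4$, with orientations forgotten.
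\end{theorem}

In particular, $\Lambda$ is independent of $\gamma$.

\begin{theorem}[{\cite[Theorem 1.3]{GLLQ}}]\label{thm:nodouble}
Almost surely, no point of a CLE loop is visited twice, either by one Brownian loop or by two different ones.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1 and the discussion before it]{LQW}}]\label{thm:LQW}
For $x\in\Ub$, let $W_x$ be the event that the component of $x$ in the complement in $\Ub$ of the excursions of $\Sigma$ has a boundary point on $\Tb$. On $W_x$, the conditional probability given $\Sigma$ that a loop of $\Lambda$ surrounds $x$ is $1/2$. Almost surely, $W_x$ occurs for some rational $x$.
\end{theorem}

The last input is the case $c=1$, $k=4$ of the up-to-constants estimate of Gao, Li and Qian, for which $\xi_1(4)=2$.

\begin{theorem}[{\cite[Theorem 3.8, Proposition 3.9 and Lemma 2.12]{GLQ}}]\label{thm:GLQ}
Let $r>1$. Run four independent Brownian motions from uniform points of $\Tb$ until they hit $e^r\Tb$, and split each of them at its last visit to $\Tb$. Let $\Lc$ be the set of those outer boundaries of loops of an independent critical soup which lie in the annulus between the two circles.

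Each initial part fails to separate the two circles with probability $\lesssim r^{-1}$. The union of the four final parts and of the clusters of $\Lc$ that they meet fails to separate the two circles with probability $\asymp r^4e^{-2r}$.
\end{theorem}

\subsection{Chords, gluings and parity}\label{subsec:chords}

A chord is an unordered pair of distinct points of $\Tb$. It \emph{covers} the points of the shorter open arc between its endpoints, and its \emph{length} is the length of that arc. By Theorem~\ref{thm:QW}, $\Xi$ is a Poisson point process with intensity
\begin{equation}\label{eq:intensity}
\tfrac12|x-y|^{-2}\,|dx|\,|dy|\qquad\text{on unordered pairs.}
\end{equation}
Almost surely, all endpoints are distinct, and so are all lengths.

For a finite set $S\subset\Xi$, let $V(S)$ be its set of endpoints. Delete the corresponding excursions from $\Lambda$. Apart from intact loops, there remain $|S|$ paths, which we call the \emph{strands} of $S$. They define a perfect matching $\pi_S$ of $V(S)$. If $S\subset S'$, one obtains $\pi_S$ by following alternately the pairs of $\pi_{S'}$ and the chords of $S'\setminus S$. A \emph{gluing} of $\Xi$ is a family of matchings with this consistency property, and $\pi:=(\pi_S)_S$ is the gluing given by $\Lambda$.

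The gluing specifies which excursions belong to the same loop, as well as their cyclic order and relative directions. By Theorem~\ref{thm:nodouble}, no loop stays on $\gamma$ during an interval of time. Hence $(\Sigma,\pi)$ determines $\Lambda$. Homeomorphisms of $\Tb$ act on chords and gluings in the obvious way.

A re-pairing of $\Xi$ is a set $\Xi'=(\Xi\setminus S)\cup S'$, where $S\subset\Xi$ is finite and $S'$ is a perfect matching of $V(S)$. A gluing is determined by its terms indexed by sets containing any given finite set. We may therefore identify the gluings of $\Xi$ and $\Xi'$ by the rule $\pi_{S'\cup T}=\pi_{S\cup T}$ for finite $T\subset\Xi\setminus S$. By the Mecke formula, a null set for the law of $\Xi$ a.s.\ contains no re-pairing of $\Xi$.

Let $N(z)$ be the number of chords covering $z$. We call $z$ a \emph{cut point} if $N(z)<\infty$. A fixed point is a.s.\ not a cut point. Thus, by the Mecke formula, no endpoint of a chord is a cut point. Let $Z^+$ be the set of cut points $z$ such that every point of some arc $(a,z)$ is covered by a chord which does not cover $z$. Define $Z^-$ in the same way with arcs $(z,b)$. Neither set is affected by re-pairings.

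Let $z^+(a,\rho)$ be the first point after $a$ which is not covered by any chord of length at most $\rho$. Define $z^-(b,\rho)$ as the last such point before $b$. For fixed $a$ and $b$, these points lie a.s.\ in $Z^+$ and $Z^-$ when they exist. Conversely, let $z\in Z^+$ and let $\rho$ be smaller than the lengths of the chords covering $z$. Then $z=z^+(a,\rho)$ for all $a$ close enough before $z$, because the finitely many longer chords that do not cover $z$ stay away from $z$. The same holds for $Z^-$. In particular, both sets are countable.

\begin{lemma}\label{lem:dense}
Almost surely, the four sets $\{z\in Z^\pm:N(z)\equiv i\}$, $i\in\{0,1\}$, are dense in $\Tb$.
\end{lemma}

\begin{proof}
We begin with the classical random covering argument \cite{Man,She}. By \eqref{eq:intensity}, the chords longer than $\eta$ leave a given point uncovered with probability $\asymp\eta^{1/2}$. They leave two points at distance $s$ uncovered with probability $\lesssim\eta s^{-1/2}$. The second moment method and compactness show that any given closed arc contains an uncovered point with positive probability. By Kolmogorov's zero-one law, it contains a cut point almost surely.

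Fix $a$. It follows that $z_n:=z^+(a,1/n)$ exists for large $n$ and tends to $a$. Fix $\rho>0$ and condition on the chords whose length is not in $(1/n,\rho]$. The number of remaining chords covering $z_n$ is a Poisson variable whose mean tends to infinity with $n$. Hence, given the chords longer than $\rho$, the event that $N(z_n)\equiv i$ infinitely often has probability at least $1/2$. Letting $\rho\to0$, L\'evy's zero-one law shows that this event is almost sure. The proof for $Z^-$ is the same.
\end{proof}

Let $J=(z,z')$ be an arc between two distinct cut points. Let $\cro(J)$ be the set of chords with exactly one endpoint in $J$. These are the chords covering exactly one of $z,z'$, so $\cro(J)$ is finite and
\begin{equation}\label{eq:cr}
|\cro(J)|\equiv N(z)+N(z').
\end{equation}
We say that $J$ is \emph{sealed} if, for every finite $S\supset\cro(J)$, no pair of $\pi_S$ joins $J$ to its complement. In that case, $\pi$ is equivalent to the pair $(\pi^J,\pi^{J^c})$ formed by the restrictions of these matchings to $J$ and to its complement. These notions are preserved by re-pairings.

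The next lemma expresses the parity of \cite{LQW} in terms of chords.

\begin{lemma}\label{lem:parity}
There is a function $\sigma\in\{0,1\}$ of $(\Xi,\pi)$ such that a.s., for all distinct cut points $z,z'$ with $N(z)\equiv N(z')$, the arc $(z,z')$ is sealed if and only if $N(z)\equiv\sigma$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:nodouble}, a cut point $z$ is visited at most once by $\Lambda$. Since $z$ is not an endpoint, other visits to $\Tb$ accumulate at such a visit from the past and from the future. Only finitely many chords cover $z$. By continuity, the visits to $\Tb$ just before the visit to $z$ therefore all lie on one side of $z$, and the same is true of those just after. Set $\chi(z)=1$ if $z$ is visited and these two sides differ. Otherwise set $\chi(z)=0$.

Let $J=(z,z')$, where $z$ and $z'$ are any two distinct cut points. The visits of a loop to $\Tb$ switch between $J$ and $(z',z)$ exactly along the excursions of $\cro(J)$ and at the ends of $J$ with $\chi=1$. Each loop switches an even number of times. By \eqref{eq:cr}, the residue $\sigma$ of $\chi(z)+N(z)$ modulo $2$ does not depend on $z$.

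Now assume $N(z)\equiv N(z')$, so that $\chi(z)=\chi(z')$. If this value is $0$, no strand of a set $S\supset\cro(J)$ switches, and $J$ is sealed. If it is $1$, add to $S$ an excursion just before and an excursion just after the visit to $z$. The strand between them shows that $J$ is not sealed. This criterion, applied to points of $Z^+$, shows that $\sigma$ is a measurable function of $(\Xi,\pi)$.
\end{proof}

We call a cut point $z$ \emph{uncrossed} if $\chi(z)=0$, that is, if $N(z)\equiv\sigma$.

\section{Diffeomorphism invariance}\label{sec:diff}

In this section, we prove Theorem~\ref{thm:diff}. Section~\ref{subsec:repair} gives its first assertion and part (i). Section~\ref{subsec:annulus} establishes a restriction property in annuli, from which we deduce part (ii) in Section~\ref{subsec:diff}.

\subsection{Re-pairing the excursions}\label{subsec:repair}

We first check that rewiring inside $O$ does not change $\gamma$. The argument is close to the proof of \cite[Lemma 4]{QW19}.

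\begin{lemma}\label{lem:stable}
Let $\Gamma$ and $\Gamma'$ be regular configurations. Suppose that $\Gamma'$ is obtained from $\Gamma$ by deleting finitely many compact subpaths contained in $O$, and joining their ends in pairs by other paths in $O$. Then $\gamma$ is a CLE loop of $\Gamma'$.
\end{lemma}

\begin{proof}
Let $d>0$ be smaller than the diameter of $\gamma$ and than its distance to the deleted paths. Take a point of the cluster of $\gamma$ within distance $d/2$ of $\gamma$. It is joined along finitely many loops to a point at distance $d/2$ from it, by a path avoiding the deleted pieces. So it lies in the closed interior of a CLE loop of $\Gamma'$ with diameter at least $d/2$.

These finitely many disjoint compact sets therefore cover $\gamma$. One of them contains $\gamma$, and hence $\ol O$. Now each cluster of $\Gamma'$ either lies in $\ol O$, or is a cluster of $\Gamma$ lying in the closed interior of another CLE loop of $\Gamma$. Thus the CLE loop that we have found is $\gamma$.
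\end{proof}

The next proof uses a form of the rewiring property of critical soups; see \cite{W16}.

\begin{proof}[Proof of the first assertion and of part (i) of Theorem~\ref{thm:diff}]
Let $\wt K(\Sigma)$ be the conditional law of $\pi$ given $\Sigma$. For a family $\eb$ of $k$ excursions in $\Ub$, let $Q_\eb$ be the joint law of $\Sigma$ and of a gluing sampled from $\wt K(\Sigma\cup\eb)$. This gluing is recorded through the matchings that involve all endpoints of $\eb$. We claim that $Q_\eb$ is a.e.\ a function of the set of these $2k$ endpoints.

For $\xb\in D^{2k}$ and a perfect matching $m$ of $\{1,\dots,2k\}$, write $\mu^D_{\xb,m}:=\bigotimes_{\{a,b\}\in m}\mu^D_{x_a,x_b}$. Let $m_0$ match $2i-1$ with $2i$. Mark $k$ disjoint oriented subpaths $p=(p_1,\dots,p_k)$ of the loops of $\Gamma$, choosing their end times according to Lebesgue measure. Let $p_i$ run from $x_{2i-1}$ to $x_{2i}$. The remainder $R$ of the configuration consists of $k$ paths and of the unmarked loops. By the Mecke formula and \eqref{eq:cut}, the resulting measure is
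\begin{equation}\label{eq:marking}
d\xb\;\mu^\Ub_{\xb,m_0}(dp)\;\mathsf W_\xb(dR),\qquad \mathsf W_\xb:=\Big(\sum_m\mu^\Ub_{\xb,m}\Big)\otimes\Pb ,
\end{equation}
where $\Pb$ is the law of the soup. Indeed, the cycles of $m\cup m_0$ correspond to the marked loops, and for each of them the factor $1/2$ in the intensity cancels the two orientations. Note that $\mathsf W_\xb$ is symmetric in the $2k$ points.

Fix a matching $m_1$ and multiply \eqref{eq:marking} by $\mu^\Ub_{\xb,m_1}(dp')$. By the symmetry just noted, $p$ and $p'$ play the same role, and both $(p,R)$ and $(p',R)$ are a.e.\ regular. Let $B$ be the event that, for the curve $\gamma$ of $(p,R)$, the paths of $p$ and $p'$ lie in $O$ and each of the $k$ paths of $R$ meets $\gamma$. By Lemma~\ref{lem:stable}, using $(p',R)$ instead gives a.e.\ the same event and, on it, the same curve.

On $B$, let $w_j$ be the part of $R$ from $x_j$ to the first hit of $\gamma$. The paths $w=(w_j)$ and $p$ form $k$ distinct excursions $\eb(w,p)$. The other excursions and the gluing are functions of $(\gamma,R)$. By Theorem~\ref{thm:QW}, the Mecke formula and \eqref{eq:cut-exc}, the joint measure of all these objects on $B$ is a constant times
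\[
\Pb(d\gamma)\,d\xb\,\prod_{j=1}^{2k}\Pb^O_{x_j}(dw_j)\;\mu^O_{\xb,m_0}(dp)\,\mu^O_{\xb,m_1}(dp')\;Q_{\psi(\eb(w,p))}.
\]
By symmetry, the same formula holds with $\eb(w,p')$ in place of $\eb(w,p)$. So the two kernels agree almost everywhere. Fix a typical $\gamma$ and map to $\Ub$, which preserves null sets. We obtain a kernel $\wt Q$ such that $Q_{\eb(w,p)}=\wt Q_w$ for every matching and a.e.\ $(w,p)$.

Since $Q_\eb$ does not depend on the marked times, $\wt Q_w$ is a.e.\ unchanged when an initial segment of $w_j$ is removed. A bounded shift-invariant functional of a Brownian motion stopped on $\Tb$ is a function of the exit point. Indeed, its expectation is a bounded harmonic function, whose limit along the path equals both the functional and the boundary value at the exit point. Applying this to each $w_j$ in turn proves the claim.

By the claim and the Mecke formula, $\wt K(\Sigma)$ is a.s.\ unchanged when finitely many excursions are resampled given their endpoints. The excursions are independent given $\Xi$, so Kolmogorov's zero-one law gives $\wt K(\Sigma)=K(\Xi)$. Part (i) now follows from the claim and the Mecke formula.
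\end{proof}

We record the following consequence.
\begin{equation}\label{eq:transfer}
\text{An almost sure property of $(\Xi,\pi)$ a.s.\ holds for $(\Xi',\pi)$, for all re-pairings $\Xi'$.}
\end{equation}

\subsection{Restriction in an annulus}\label{subsec:annulus}

We now compare the soup in an annulus with the soup in its filling. A comparison of this kind is used in \cite{KW}, and a chordal restriction property of boundary-touching loops is proved in \cite{Q19}.

Call a Jordan curve $\ell$ a \emph{contour} of a configuration if every loop meeting $\ol{O_\ell}$ is contained in it, and $\ell$ lies in the closure of a cluster made of such loops. Two contours surrounding $0$ have nested interiors. In a regular configuration, $\gamma$ is the largest of them.

Let $A$ be the domain between two disjoint Jordan curves surrounding $0$. Let $F$ be the bounded component of its complement, and let $D=A\cup F$. In this subsection, $\Gamma$ is a critical soup in $D$ and $\Gamma_A$ is the set of its loops in $A$. Let $\gamma_A$ be the largest contour of $\Gamma_A$ which lies in $A$ and surrounds $F$, if there is one. Let $\Lambda_A$ be the image under $\psi_{\gamma_A}$ of the loops of $\Gamma_A$ touching $\gamma_A$.

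\begin{lemma}\label{lem:annulus}
The law of $\gamma_A$, on the event that it exists, is equivalent to the law of $\gamma$ on the event $\{F\subset O\}$. Given $\gamma_A$, the law of $\Lambda_A$ is that of $\Lambda$ conditioned to avoid $\psi_{\gamma_A}(F)$.
\end{lemma}

\begin{proof}
Let $E$ be the event that $F\subset O$ and that no loop meets both $F$ and $\gamma$. Let $E'$ be the event that $\gamma_A$ exists and that no loop meets both $F$ and $\gamma_A$. We first show that a.s.\ $E=E'$, and that $\gamma=\gamma_A$ on this event.

On $E'$, the curve $\gamma_A$ is a contour of $\Gamma$, so $O_{\gamma_A}\subset O$. The cluster of $\gamma$ is either contained in $\ol{O_{\gamma_A}}$ or disjoint from it. In the second case $\gamma$ is a contour of $\Gamma_A$. In both cases, $\gamma=\gamma_A$.

On $E$, it suffices to find a cluster of $\Gamma_A$ in $\ol O$ whose closure contains $\gamma$, since every contour of $\Gamma_A$ surrounding $0$ lies in $\ol O$. Condition on $\gamma$ and on the loops touching it. They stay at some distance $d>0$ from $F$. Let $\Gamma^\rho$ be the set of loops in $O$ with diameter at most $\rho$. Its law is absolutely continuous with respect to that of the soup in $O$. By Theorem~\ref{thm:QW}, the union of $\Gamma^\rho$ and the loops touching $\gamma$ therefore a.s.\ has a cluster whose closure contains $\gamma$.

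As $\rho\downarrow0$, the supremum of the diameters of the clusters of $\Gamma^\rho$ decreases to a tail-measurable limit. This limit is constant, and it is zero by Proposition~\ref{prop:SW}. Once the supremum is below $d$, the cluster found above cannot contain a loop meeting $F$. This proves that $E=E'$.

Finally, $\Pb(E\mid\gamma)>0$ on $\{F\subset O\}$, and $\Pb(E'\mid\Gamma_A)$ is a positive function of $\gamma_A$ alone when $\gamma_A$ exists. Both assertions follow, using the independence of $\Lambda$ and $\gamma$.
\end{proof}

\subsection{From conformal maps to diffeomorphisms}\label{subsec:diff}

The kernel $K$ is only known to be Borel. The next lemma nevertheless allows us to take limits.

\begin{lemma}\label{lem:lusin}
Let $\Upsilon$ be a random set of chords with distinct endpoints, finitely many of which exceed any given length. Let $g_n,g$ be homeomorphisms of $\Tb$ with $g_n\to g$ uniformly. Assume that the chords of $g\Upsilon$ a.s.\ have distinct lengths, and that the law of $g_n\Upsilon$ tends to that of $g\Upsilon$ in total variation. If $K(g_n\Upsilon)=g_nK(\Upsilon)$ a.s.\ for every $n$, then $K(g\Upsilon)=gK(\Upsilon)$ a.s.
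\end{lemma}

\begin{proof}
List chords by decreasing length, so that $g_n\Upsilon\to g\Upsilon$ in the product topology. Let $K_j$ be the law under $K$ of the matching associated with the first $j$ chords. By Lusin's theorem, $K_j$ is weakly continuous on a compact set which contains $g\Upsilon$ with probability at least $1-\eta$. For large $n$, this set contains $g_n\Upsilon$ with probability at least $1-2\eta$. Hence $K_j(g_n\Upsilon)\to K_j(g\Upsilon)$ in probability.

For large $n$, the first $j$ chords of $g_n\Upsilon$ and of $g\Upsilon$ come from the same set $S\subset\Upsilon$. Then $K_j(g_n\Upsilon)$ is the law of $g_n(\pi_S)$ under $K(\Upsilon)$, and this converges to the law of $g(\pi_S)$.
\end{proof}

If $h$ is a diffeomorphism, the intensity of $h^{-1}\Xi$ has density $\frac12|h'(x)h'(y)|\,|h(x)-h(y)|^{-2}$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\sup_{x\ne y}\bigg|\frac{|h'(x)h'(y)|^{1/2}}{|h(x)-h(y)|}-\frac1{|x-y|}\bigg|
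\end{equation}
is finite for smooth $h$, so that the laws of $h\Xi$ and $\Xi$ are equivalent. It tends to $0$ as $h\to\mathrm{id}$ in $C^2$. By \eqref{eq:hellinger} and Lemma~\ref{lem:lusin}, the set of diffeomorphisms satisfying (ii) is closed in $C^\infty$.

\begin{proof}[Proof of part (ii) of Theorem~\ref{thm:diff}]
By density, we may assume that $g$ is analytic. For $r<1$ close to $1$, it extends conformally to a neighborhood of the closure of $A=\{r<|z|<1/r\}$. Then $A'=g(A)$ also surrounds $0$. Let $F$ and $F'$ be the holes of $A$ and $A'$.

The map $g$ sends the soup in $A$ to a soup in $A'$, and $\gamma_A$ to $\gamma_{A'}$. By Lemma~\ref{lem:annulus}, for almost every value $\ell$ of $\gamma_A$, the map
\[
g_\ell:=\psi_{g(\ell)}\circ g\circ\psi_\ell^{-1}
\]
sends the law of $\Lambda$ conditioned to avoid $\psi_\ell(F)$ to the law of $\Lambda$ conditioned to avoid $\psi_{g(\ell)}(F')$. By Schwarz reflection, $g_\ell$ is an analytic diffeomorphism of $\Tb$.

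Both conditioning events are $\Sigma$-measurable. So $K(g_\ell\Xi)=g_\ell K(\Xi)$ a.s.\ on the event that $\Sigma$ avoids $\psi_\ell(F)$. This event has a.s.\ positive probability given $\Xi$: the excursions are conditionally independent, each can avoid $\psi_\ell(F)$, and their probabilities of hitting it are summable. The identity involves only $\Xi$, so it holds almost surely.

For any $\eta>0$, the curve $\gamma$ of the soup in $A\cup F$ lies within distance $\eta$ of $\Tb$ with positive probability. To see this, add a loop winding close to $\Tb$ to a soup whose clusters are all small. We can therefore choose curves $\ell_n$ as above which approach $\Tb$. By Carath\'eodory's kernel theorem, $\psi_{\ell_n}^{-1}$ and $\psi_{g(\ell_n)}$ tend to the identity locally uniformly in $\Ub$. So $g_{\ell_n}\to g$ uniformly on a circle $r'\Tb$ with $r<r'<1$. By reflection and the maximum principle, the convergence is uniform on $\{r'\le|z|\le1/r'\}$, and hence holds in $C^\infty(\Tb)$. This completes the proof.
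\end{proof}

\section{Splitting lemma}\label{sec:splitting}

This section is devoted to the following statement.

\begin{lemma}[Splitting lemma]\label{lem:splitting}
Almost surely, the following holds for all distinct $z\in Z^+$ and $z'\in Z^-$ with $N(z)\equiv N(z')$. Under $K(\Xi)$ conditioned on $J=(z,z')$ being sealed (if this has positive probability), $\pi^J$ and $\pi^{J^c}$ are independent.
\end{lemma}

\subsection{General proof strategy}

By re-pairing, we reduce to arcs $J$ with $\cro(J)=\emptyset$, which we call \emph{islands}. In a logarithmic coordinate, the chords in an island form a stationary Poisson process on $\Rb$. Translations of this process are limits of compactly supported diffeomorphisms. Hence translating the inside of the island, together with its gluing, preserves its joint law with the outside (Section~\ref{subsec:islands}).

By the ergodic theorem, the inside can then depend on the outside only through its ergodic component. In Section~\ref{subsec:01}, we show that this component is deterministic. For that step we return to the loop soup, and merge two independent clusters by adding a loop.

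\subsection{Translating an island}\label{subsec:islands}

Fix distinct $a,b\in\Tb$, and fix $\rho$ smaller than the length of $(b,a)$. Let $E_0$ be the event that $z=z^+(a,\rho)$ and $z'=z^-(b,\rho)$ are distinct points of $(a,b)$, and that $J=(z,z')$ satisfies $\cro(J)=\emptyset$. Let $E=E(a,b,\rho)$ be the event that, in addition, $J$ is sealed.

Let $\Xi^J$ be the set of chords with both endpoints in $J$. Define $\phi_J:J\to\Rb$ by $\phi_J(x)=\log(|x-z|/|x-z'|)$. On $E$, set
\[
X:=(J,\ \Xi\setminus\Xi^J,\ \pi^{J^c}),\qquad Y:=\phi_J(\Xi^J,\pi^J).
\]
Let $\tau_t$ be the translation of $\Rb$ by $t$, and let $k(s):=1/(2\sinh(|s|/2))$.

\begin{lemma}\label{lem:island}
On $E_0$, given $J$ and $\Xi\setminus\Xi^J$, the process $\phi_J(\Xi^J)$ is Poissonian with intensity $\frac12k(u-v)^2\,du\,dv$. Moreover, under $\Pb(\cdot\mid E)$, the pairs $(X,\tau_tY)$ and $(X,Y)$ have the same law for every $t\in\Rb$.
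\end{lemma}

\begin{proof}
Let $I\subset(a,b)$ be a deterministic open arc. By the choice of $\rho$, the event $\{I\subset J\}$, and $J$ itself on that event, depend only on $\Xi\setminus\Xi^I$. Exhausting $J$ by dyadic arcs, we see that given $J$ and $\Xi\setminus\Xi^J$, the process $\Xi^J$ is Poissonian with intensity \eqref{eq:intensity}. These data determine $E_0$. Since $e^{\phi_J}$ is the restriction of a M\"obius map, the first assertion follows by a change of variables.

Choose a countable family of diffeomorphisms such that, for any arc, each diffeomorphism with compact support in that arc is a $C^\infty$ limit of members with compact support in it. Theorem~\ref{thm:diff}(ii) holds for the whole family at once. Condition on a typical value of $(J,\Xi\setminus\Xi^J)$ in $E_0$. By \eqref{eq:taylor} and Lemma~\ref{lem:lusin}, under the conditional law we have $K(g\Xi)=gK(\Xi)$ a.s.\ for each smooth $g$ with compact support in $J$.

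Let $\theta$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For large $n$, the map $g_n(u):=u+t\theta(u/n)$ is a diffeomorphism of $\Rb$ with $|g_n'-1|\lesssim n^{-1}$ and $|g_n''|\lesssim n^{-2}$. The function $\log(|s|k(s))$ is Lipschitz. It follows that
\[
\bigg|\log\frac{\sqrt{g_n'(u)g_n'(v)}\;k(g_n(u)-g_n(v))}{k(u-v)}\bigg|\le\frac{C|u-v|}n .
\]
The left side vanishes unless $u$ or $v$ lies in $[-2n,2n]$. So the square of the norm in \eqref{eq:hellinger} is at most a constant times
\[
n\int_\Rb k(s)^2\big(e^{C|s|/n}-1\big)^2\,ds\lesssim\frac1n .
\]

Let $h_t$ be equal to $\phi_J^{-1}\tau_t\phi_J$ on $J$ and to the identity elsewhere. It preserves the conditional law of $\Xi$. It is also the uniform limit of the maps $\phi_J^{-1}g_n\phi_J$, extended by the identity. Lemma~\ref{lem:lusin} now gives $K(h_t\Xi)=h_tK(\Xi)$. Thus $h_t$ preserves the conditional law of $(\Xi,\pi)$. It also preserves $E$ and $X$, and it translates $Y$.
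\end{proof}

The events $E(a,b,\rho)$ account for all sealed arcs, in the following sense. Let $z\in Z^+$ and $z'\in Z^-$ be distinct, with $N(z)\equiv N(z')$, and let $J=(z,z')$. By \eqref{eq:cr}, $|\cro(J)|$ is even. Match the endpoints of these chords in $J$ among themselves, and do the same with those outside $J$. In the resulting re-pairing $\Xi'$, no chord crosses $J$. By the remark before Lemma~\ref{lem:dense},
\begin{equation}\label{eq:reduce}
\text{$\Xi'$ satisfies $E_0$ with this arc $J$, for some $(a,b,\rho)$ in a fixed countable dense set.}
\end{equation}

\subsection{Zero-one law}\label{subsec:01}

We first fix a way to read the ergodic component near an end of an island. Let $y$ be a set of chords of $\Rb$ equipped with a gluing. Take $j\ge1$, a perfect matching $m$ of $\{1,\dots,2j\}$, and a compactly supported Lipschitz function $f:\Rb^{2j}\to[0,1]$. Consider the supremum of $f(u_1,\dots,u_{2j})$ over all lists such that the $\{u_{2i-1},u_{2i}\}$ are $j$ distinct chords of $y$ whose endpoints are glued according to $m$. The supremum of the empty set is $0$. Countably many of these suprema determine $y$. They define a Borel injection $y\mapsto\iota(y)\in[0,1]^{\mathbb N}$.

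For $z\in Z^+$, take the chords with both endpoints in a short arc $(z,w)$, together with the matchings $\pi_S$ of finite sets of such chords. Let $Y_z$ be their image under $x\mapsto\log|x-z|$. Set
\[
\Theta^+(z):=\lim_{T\to\infty}\frac1T\int_0^T\delta_{\iota(\tau_tY_z)}\,dt ,
\]
if this weak limit exists. For $z\in Z^-$, define $\Theta^-(z)$ in the same way, using an arc $(w,z)$, the coordinate $-\log|x-z|$ and the translations $\tau_{-t}$. The test functions are Lipschitz with compact support. Hence the existence and the value of these limits do not depend on $w$. For the same reason, they are unchanged if we add to the coordinate a function with a finite limit at $z$.

\begin{lemma}\label{lem:label}
The following hold almost surely.
\begin{enumerate}
\item[(a)] For every uncrossed $z\in Z^+$, there are uncrossed cut points $w$ arbitrarily close after $z$ with $\cro((z,w))=\emptyset$. The symmetric statement holds for $Z^-$.
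\item[(b)] The limits $\Theta^\pm(z)$ exist at all uncrossed $z\in Z^\pm$, and they have a common value $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider the ends $z,z'$ of $J$ on an event $E(a,b,\rho)$. As in Lemma~\ref{lem:dense}, with positive probability some point of $\Rb$ lies between the endpoints of no chord of the Poisson process in Lemma~\ref{lem:island}. By ergodicity, such points a.s.\ accumulate at $\pm\infty$. They give cut points $w\in J$ with $\cro((z,w))=\cro((w,z'))=\emptyset$, and these are uncrossed by \eqref{eq:cr}. Next, $Y$ is stationary under $\Pb(\cdot\mid E)$. By Birkhoff's theorem, $\Theta^+(z)$ and $\Theta^-(z')$ exist, and both equal the conditional law of $\iota(Y)$ given the invariant $\sigma$-algebra.

Now let $z\in Z^+$ and $z'\in Z^-$ be any distinct uncrossed points. By \eqref{eq:reduce} and \eqref{eq:transfer}, the same conclusions hold for a re-pairing of $\Xi$. If $w$ is close enough to $z$, the arc $(z,w)$ contains no endpoint of a re-paired chord. It is then a sealed island for $\Xi$ too, with the same chords and the same matchings. The same is true near $z'$. This proves (a) and $\Theta^+(z)=\Theta^-(z')$. The pair was arbitrary, so (b) follows from Lemma~\ref{lem:dense}.
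\end{proof}

\begin{lemma}\label{lem:01}
The random measure $\Theta$ is almost surely constant.
\end{lemma}

\begin{proof}
Each CLE loop $\ell$ of $\Gamma$ has its own measure $\Theta_\ell$, which does not depend on the choice of the uniformizing map. By Theorem~\ref{thm:QW}, given the CLE loops, these measures are independent copies of $\Theta$. Let $\ell_\pm$ be the CLE loop surrounding $\pm1/2$. Let $\lambda$ be an independent loop whose law is equivalent to $\mu_\Ub^{\mathrm{loop}}$. Then $\Gamma^*:=\Gamma\cup\{\lambda\}$ has all the almost sure properties of $\Gamma$.

Let $H$ be the following event.
\begin{itemize}
\item The curves $\ell_\pm$ are within Hausdorff distance $1/100$ of $\partial B(\pm1/2,1/4)$.
\item All other CLE loops of $\Gamma$ have diameter less than $1/100$.
\item The loop $\lambda$ lies in $B(0,3/5)$ and visits both $O_{\ell_+}$ and $O_{\ell_-}$.
\end{itemize}
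We have $\Pb(H)>0$, as one sees by adding two loops to a soup whose clusters are all small.

On $H$, the sets $\ol{O_{\ell_+}}$, $\ol{O_{\ell_-}}$ and $\lambda$ lie in the closed interior of a single CLE loop $\ell^*$ of $\Gamma^*$. The cluster of $\ell^*$ is contained in the union of $\lambda$ and of the closed interiors of the CLE loops of $\Gamma$ that $\lambda$ meets. In the half-plane $\{\operatorname{Re}z>7/10\}$, this union agrees with $\ol{O_{\ell_+}}$. By the Schoenflies theorem, a rightmost point of $\ell_+$ has a neighborhood $U$ in this half-plane such that $U\setminus\ol{O_{\ell_+}}$ is connected. This set contains points further to the right, so it lies outside $\ell^*$. Therefore $O_{\ell^*}\cap U=O_{\ell_+}\cap U$.

Near this rightmost point, the two uniformizing maps differ by a map which is conformal across $\Tb$. Moreover, the excursions with an endpoint there are the same for $\ell_+$ and $\ell^*$, with finitely many exceptions. Choose there an uncrossed point $z\in Z^+$ for $\ell_+$. Both properties depend only on the small excursions near $z$ and on the germ of a possible visit to $z$. So they also hold for $\ell^*$.

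Take $w$ from Lemma~\ref{lem:label}(a), so close to $z$ that no exceptional excursion ends in $[z,w]$. Then $(z,w)$ is a sealed island for both curves, and it carries the same loops in both cases. The two logarithmic coordinates differ by a function with a finite limit at $z$. Hence $\Theta_{\ell^*}=\Theta_{\ell_+}$. In the same way, $\Theta_{\ell^*}=\Theta_{\ell_-}$.

The event $H$ depends only on $\lambda$ and on the CLE loops of $\Gamma$. Given $H$, the measures $\Theta_{\ell_+}$ and $\Theta_{\ell_-}$ are thus independent copies of $\Theta$ which are a.s.\ equal. So $\Theta$ is constant.
\end{proof}

\subsection{Proof of the splitting lemma}

\begin{proof}[Proof of Lemma~\ref{lem:splitting}]
Fix an event $E=E(a,b,\rho)$ of positive probability. Let $f$ be bounded and measurable, and let $h$ be continuous on $[0,1]^{\mathbb N}$. By Lemmas~\ref{lem:island}, \ref{lem:label} and~\ref{lem:01},
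\[
\Eb\big(f(X)h(\iota Y)\mid E\big)=\Eb\Big(f(X)\,\frac1T\int_0^Th(\iota\tau_tY)\,dt\;\Big|\;E\Big)\xrightarrow[T\to\infty]{}\Eb\big(f(X)\mid E\big)\int h\,d\Theta .
\]
So $X$ and $Y$ are independent given $E$. Conditioning further on $\Xi$ amounts to conditioning on a function of $X$ and on a function of $Y$, which preserves independence. Thus, a.s.\ on $E_0$, the restriction of $K(\Xi)$ to the gluings for which $J$ is sealed is a product measure. The general case follows from \eqref{eq:reduce}, \eqref{eq:transfer} and Theorem~\ref{thm:diff}(i).
\end{proof}

\section{Approximate double points and isoperimetry}\label{sec:pivotal}

We now work with the soup $\Gamma$ in $\Ub$, before applying $\psi$. Let $\delta\in(0,1/4)$, $0<\eps<\delta/100$ and $v\in B(0,1-2\delta)$. A \emph{passage} is a subpath of a loop which starts and ends on $\partial B(v,\delta)$, stays in $B(v,\delta)$ in between, and meets $B(v,\eps)$. We call $v$ an \emph{approximate double point} if $\gamma$ meets $B(v,\eps)$ and the loops in $\ol O$ make at least two passages. Let $M_\eps=M_\eps(\delta)$ be the number of approximate double points in $\frac\eps2\Zb^2\cap B(0,1-2\delta)$.

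\subsection{First moment estimate}

The next bound is a variant of \cite[Lemma 5.3]{GLQ}. We derive it from Theorem~\ref{thm:GLQ} so as to cover passages of the same loop and of different loops together.

\begin{lemma}\label{lem:first}
The probability that $v$ is an approximate double point is at most $C(\delta)\eps^2$.
\end{lemma}

\begin{proof}
Write $B_s=B(v,s)$, and allow constants to depend on $\delta$. Let $\Lc$ be the set of those outer boundaries of loops of $\Gamma$ which lie in $B_{\delta/2}\setminus\ol{B_{4\eps}}$. Call a family of paths \emph{open} if its union with the clusters of $\Lc$ that it meets does not separate $\partial B_{4\eps}$ from $\partial B_{\delta/2}$. If $v$ is an approximate double point, then two passages form an open pair. Indeed, they and the attached clusters lie in $\ol O$, while the exterior of $\gamma$ joins $B_\eps$ to infinity.

Orient the loops. In each passage, consider the piece between the first visit to $\ol{B_\eps}$ and the next visit to $\partial B_{2\eps}$. Given everything else, these pieces are independent Brownian motions conditioned on their exit points. Their expected durations are $\gtrsim\eps^2$, and they have no effect on openness. So if $T(\omega)$ is the time spent by a passage $\omega$ in $B_{2\eps}$, the probability in the lemma is at most a constant times
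\begin{equation}\label{eq:weighted}
\eps^{-4}\,\Eb\sum_{\omega_1\ne\omega_2}T(\omega_1)T(\omega_2)\,\mathbf 1_{\{(\omega_1,\omega_2)\text{ is open}\}} .
\end{equation}

By the Mecke formula and \eqref{eq:cut}, marking two Lebesgue times in the soup gives the measure
\[
dx\,dy\,\big(\tfrac14\mu^\Ub_{x,x}\otimes\mu^\Ub_{y,y}+\tfrac12\mu^\Ub_{x,y}\otimes\mu^\Ub_{y,x}\big)\otimes\Pb .
\]
In \eqref{eq:weighted}, we have $x,y\in B_{2\eps}$, and both paths reach $\partial B_\delta$. Cut each path at its first and last visits $a,b$ to $\partial B_{\delta/2}$. The middle part has mass $G_\Ub(a,b)-G_{B_\delta}(a,b)\lesssim1$. The four end parts are independent Brownian motions from $x,x,y,y$ stopped on $\partial B_{\delta/2}$. They form an open family, and $\Lc$ comes only from the unmarked loops. Their first hitting points on $\partial B_{4\eps}$ have bounded densities with respect to the uniform law.

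The integral over $x$ and $y$ cancels the factor $\eps^{-4}$. It remains to bound the probability that four Brownian motions from uniform points of $\partial B_{4\eps}$ form an open family. We apply Theorem~\ref{thm:GLQ} with $r=\log(\delta/8\eps)$. The event that an initial part does not separate is rotation invariant. It is therefore independent of the last exit point, and hence of the final part. We obtain the bound $r^{-4}\cdot r^4e^{-2r}\lesssim\eps^2$.
\end{proof}

\begin{corollary}\label{cor:sqrt}
For fixed $\delta$, we have $\Eb(\sqrt{M_\eps})\to0$ as $\eps\to0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:first}, $\Eb(M_\eps)$ is bounded. By the Cauchy--Schwarz inequality, it suffices to show that a.s.\ $M_\eps=0$ for all small $\eps$.

Suppose instead that approximate double points $v_\eps$ exist along a sequence $\eps\to0$. In each of two passages, choose a time at which it is in $B(v_\eps,\eps)$. Only finitely many loops have diameter at least $\delta/2$. Along a subsequence, the loops are thus fixed and the times converge. If the two loops are the same, the limiting times are distinct, because the loop reaches $\partial B(v_\eps,\delta)$ on both time intervals between the chosen times. In the limit we get two visits to the same point of $\gamma$, which contradicts Theorem~\ref{thm:nodouble}.
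\end{proof}

\subsection{An isoperimetric inequality}

The following is a weak form of the inequality of Talagrand \cite{Tal}, in the version for general product spaces due to Bobkov and G\"otze \cite{BG}. We include a proof, which uses Bobkov's induction \cite{Bob}.

\begin{lemma}\label{lem:iso}
Let $f$ be a $\{0,1\}$-valued function of $n$ independent random variables, each taking finitely many values. Call a coordinate \emph{pivotal} if changing that coordinate alone can change $f$. If $P$ is the number of pivotal coordinates, then $\Var f\le\frac12\Eb(\sqrt P)$.
\end{lemma}

\begin{proof}
Let $I(x)=x(1-x)$. Let $\Eb_i$ and $\Var_i$ act on the $i$-th coordinate only. We show that for all $[0,1]$-valued $f$,
\begin{equation}\label{eq:bobkov}
I(\Eb f)\le\Eb\Big[\Big(I(f)^2+\sum_{i=1}^n\Var_if\Big)^{1/2}\Big].
\end{equation}
For $n=1$, put $a=\Eb I(f)$ and $V=\Var f$. Then $I(\Eb f)=a+V\le1/4$, so $I(\Eb f)^2\le a^2+V$. Jensen's inequality gives \eqref{eq:bobkov}.

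For $n>1$, apply the induction hypothesis to $\bar f=\Eb_nf$. We have
\[
I(\bar f)\le\Eb_n\sqrt{I(f)^2+\Var_nf},\qquad\sqrt{\Var_i\bar f}\le\Eb_n\sqrt{\Var_if}\quad(i<n).
\]
Convexity of the Euclidean norm then gives \eqref{eq:bobkov}.

If $f$ is $\{0,1\}$-valued, then $I(f)=0$ and $I(\Eb f)=\Var f$. Moreover $\Var_if\le1/4$, and $\Var_if=0$ unless $i$ is pivotal.
\end{proof}

\section{Proof of Theorem~\ref{main-thm}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Let $\sigma$ be the parity from Lemma~\ref{lem:parity}, and let $\Gc$ be the $\sigma$-algebra generated by $(\gamma,\Sigma,\sigma)$. By Theorems~\ref{thm:QW} and~\ref{thm:diff}, the law of $\pi$ given $\Gc$ is $K(\Xi)$ conditioned on the value of $\sigma$. We show that this law is a point mass.

Fix $n$, and let $S_0$ be the set of the $n$ longest chords. Label their endpoints counterclockwise, starting from $1\in\Tb$. Fix a perfect matching $m$ of the labels, and let $f=\mathbf 1_{\{\pi_{S_0}=m\}}$. Let $H_\delta\in\Gc$ be the event that $\gamma\subset B(0,1-3\delta)$ and that the $n$ excursions in $O$ corresponding to $S_0$ have diameter greater than $2\delta$. We work on $H_\delta$, and take $\eps<\delta/100$.

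By Lemma~\ref{lem:dense}, we can choose, in a $\Gc$-measurable way, uncrossed points $z_1,\dots,z_{q-1}\in Z^+$ and $z_q\in Z^-$, in counterclockwise order, such that the arcs
\[
J_0=(z_q,z_1),\qquad J_i=(z_i,z_{i+1})\quad(1\le i<q)
\]
have preimages under $\psi$ of diameter less than $\eps/2$. Let $S=S_0\cup\bigcup_i\cro(J_i)$. All these arcs are sealed, so $\pi_S$ is the union of its restrictions $\pi^{(i)}$ to the $J_i$.

For $1\le i<q$, apply the splitting lemma to the arc $(z_i,z_q)$. It shows that, given $\Gc$, the family $(\pi^{(j)})_{j\ge i}$ is independent of $(\pi^{(j)})_{j<i}$. Hence the $\pi^{(i)}$ are mutually independent given $\Gc$. Assign each $J_i$ to a point $v\in\frac\eps2\Zb^2$ with $\psi^{-1}(J_i)\subset B(v,\eps)$. Let $X_v$ be the union of the $\pi^{(i)}$ assigned to $v$. Given $\Gc$, the variables $X_v$ are independent, they take finitely many values, and they determine $f$.

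We claim that if $X_v$ is pivotal, then $v$ is an approximate double point. Each strand of $S_0$ is a concatenation of strands of $S$ and of excursions in $S\setminus S_0$. Suppose that at most one strand of $S_0$ uses a pair of $X_v$. Then changing $X_v$ leaves $n-1$ pairs of $\pi_{S_0}$ unchanged, and therefore also the last one. So if $X_v$ is pivotal, the preimages under $\psi$ of two different strands of $S_0$ visit $\gamma\cap B(v,\eps)$. Each of them is preceded and followed along its loop by an excursion of $S_0$, and these excursions leave $B(v,\delta)$. The two visits thus belong to different passages, which proves the claim.

By Lemma~\ref{lem:iso} and Corollary~\ref{cor:sqrt},
\[
\Eb\big(\Var(f\mid\Gc)\,\mathbf 1_{H_\delta}\big)\le\tfrac12\,\Eb\big(\sqrt{M_\eps}\big)\xrightarrow[\eps\to0]{}0 .
\]
The left side does not depend on $\eps$, and $\Pb(H_\delta)\to1$ as $\delta\to0$. Hence $\Var(f\mid\Gc)=0$ almost surely. Since $n$ and $m$ are arbitrary, $K(\Xi)$ conditioned on $\sigma$ is a.s.\ a point mass. In other words, $\pi$ is a measurable function of $(\Xi,\sigma)$. As $(\Sigma,\pi)$ determines $\Lambda$, we can write $\Lambda=\mathsf L_\sigma(\Sigma)$.

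Finally, by Theorem~\ref{thm:LQW}, the conditional law of $\Lambda$ given $\Sigma$ a.s.\ gives mass $1/2$ to some event. This law is carried by $\mathsf L_0(\Sigma)$ and $\mathsf L_1(\Sigma)$. So these two configurations are distinct, and $\Pb(\sigma=0\mid\Sigma)=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:soup}]
Start from a critical soup in $\Ub$. Inside each CLE loop, remove the Brownian loops touching it, and repeat with the remaining soup. By Theorem~\ref{thm:QW}, the curves obtained form a nested CLE$_4$ $(\ell_j)$. Given these curves, the collections removed are conformal images of independent copies of $\Lambda$, where the uniformizing map of $\ell_j$ is chosen as a measurable function of $\ell_j$.

Every Brownian loop is removed at some stage. Indeed, it disconnects some disk with a rational center $x$ from infinity. If it were never removed, that disk would lie inside the CLE loops of all generations around $x$. But their conformal radii seen from $x$ tend to $0$, since the successive ratios are i.i.d.\ and less than $1$.

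Now apply Theorem~\ref{main-thm} in each $\ell_j$. The soup determines data $(\ell_j,\Sigma_j,\sigma_j)_j$ with the stated law, and it is a.s.\ equal to a measurable function of these data.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} 90, 1999.

\bibitem{Bob} S.~G.~Bobkov. An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25, 1997.

\bibitem{BG} S.~G.~Bobkov and F.~G\"otze. Discrete isoperimetric and Poincar\'e-type inequalities. \emph{Probab. Theory Related Fields} 114, 1999.

\bibitem{Eng} J.~Enguehard. Sharp crossing exponents, truncated percolation, and boundary excursions in the Brownian loop soup. arXiv:2611.35214.

\bibitem{GLLQ} Y.~Gao, X.~Li, R.~Liu and W.~Qian. Non-existence of several random fractals in Brownian motion and Brownian loop soup. arXiv:2507.20324.

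\bibitem{GLQ} Y.~Gao, X.~Li and W.~Qian. Multiple points on the boundaries of Brownian loop-soup clusters. \emph{Ann. Probab.} 54, 2026. arXiv:2205.11468.

\bibitem{KW} A.~Kemppainen and W.~Werner. The nested simple conformal loop ensembles in the Riemann sphere. \emph{Probab. Theory Related Fields} 165, 2016.

\bibitem{Law} G.~F.~Lawler. \emph{Conformally invariant processes in the plane}. Amer. Math. Soc., 2005.

\bibitem{LW} G.~F.~Lawler and W.~Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128, 2004.

\bibitem{LQW} M.~Lehmkuehler, W.~Qian and W.~Werner. Parity questions in critical planar Brownian loop-soups (or ``where did the free planar bosons go?''). arXiv:2403.07830.

\bibitem{Man} B.~B.~Mandelbrot. Renewal sets and random cutouts. \emph{Z. Wahrsch. Verw. Gebiete} 22, 1972.

\bibitem{Mar} G.~A.~Margulis. Probabilistic characteristics of graphs with large connectivity. \emph{Problemy Peredachi Informatsii} 10, 1974.

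\bibitem{Q19} W.~Qian. Conditioning a Brownian loop-soup cluster on a portion of its boundary. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.

\bibitem{Q21} W.~Qian. Generalized disconnection exponents. \emph{Probab. Theory Related Fields} 179, 2021.

\bibitem{QW18} W.~Qian and W.~Werner. The law of a point process of Brownian excursions in a domain is determined by the law of its trace. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{QW19} W.~Qian and W.~Werner. Decomposition of Brownian loop-soup clusters. \emph{J. Eur. Math. Soc.} 21, 2019.

\bibitem{SS} O.~Schramm and S.~Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39, 2011.

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.

\bibitem{She} L.~A.~Shepp. Covering the line with random intervals. \emph{Z. Wahrsch. Verw. Gebiete} 23, 1972.

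\bibitem{Tal} M.~Talagrand. Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem. \emph{Geom. Funct. Anal.} 3, 1993.

\bibitem{W16} W.~Werner. On the spatial Markov property of soups of unoriented and oriented loops. In \emph{S\'eminaire de Probabilit\'es XLVIII}, Springer, 2016.

\end{thebibliography}

\end{document}
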